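\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{fact}[teo]{Fact}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{coralpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{ese}[teo]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\hq}{/\!\!/}
\newcommand{\MT}{\mathrm{MTSO}(2)}
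\newcommand{\BSO}{B\mathrm{SO}(2)}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\wt}{wt}

\title[Line bundles and stable homology for arbitrary linear groups]{The line bundles and the stable homology of the universal moduli stack of principal bundles for an arbitrary linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary complex linear algebraic group $G$, possibly disconnected or finite, we determine the Picard group and the stable integral homology of the universal moduli stack of $G$-bundles on curves of large genus. To this end we prove Harer's stability theorem and the Madsen--Weiss theorem, with an explicit range, for surfaces mapping to any space with virtually polycyclic fundamental group.
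\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is devoted to the \emph{universal moduli stack of $G$-bundles} $\Bun_{G,g,n}$, which parametrizes $G$-bundles on smooth $n$-pointed complex curves of genus $g$, for an \emph{arbitrary} linear algebraic group $G$. Examples are the universal Jacobian, the stack of orthogonal bundles and, for $G$ finite, the stack of unramified Galois covers with group $G$.

Line bundles on these stacks are the starting point of the theory of generalized theta functions. For connected $G$ they were classified by Biswas--Hoffmann \cite{BH} on a fixed curve, and by Fringuelli--Viviani on the universal curve \cite{FV1,FV2} and on large classes of families of curves \cite{FV3}. These works proceed by restriction to a maximal torus, which gives no information when $G$ is finite. On the other hand, Dijkgraaf--Witten \cite{DW} attach a Chern--Simons theory to every class in $H^4(BG,\bbZ)$, whether $G$ is connected or not. One would like to know whether these classes account for all line bundles, and more generally what all the characteristic classes of families of $G$-bundles on curves are.

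For connected $G$ the second question is answered, in large genus, by the extension of the Madsen--Weiss theorem \cite{MW} due to Cohen--Madsen \cite{CM1,CM2}. That theorem requires $BG$ to be simply connected. We remove this hypothesis and answer both questions for every $G$, in large genus.

\vspace{0.1cm}

The bound on the genus depends on one invariant. For a group $\pi$, let $h(\pi)$ be the least $h\geq 1$ with the following property: every homomorphism to $\pi$ from the fundamental group of a surface of genus $h$ with one boundary circle is trivial on some embedded one-holed torus. We set $h(\pi)=\infty$ if there is no such $h$. By Lemma \ref{L:h}, we have $h(\pi)\leq 2|\pi|$ for $\pi$ finite, and $h(\pi)<\infty$ for $\pi$ virtually polycyclic.

A $G$-bundle on a curve $C$ induces a $\pi_0(G)$-cover of $C$. If this cover is disconnected, the bundle reduces to a proper subgroup of finite index. We therefore consider only bundles whose cover is connected. For $\delta\in H_2(BG,\bbZ)$ we denote by
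$$\Bun_{G,g,n}^{\delta}\subseteq \Bun_{G,g,n}$$
the open and closed substack of those whose classifying map sends $[C]$ to $\delta$. If $G$ is connected, then $H_2(BG,\bbZ)=\pi_1(G)$ and this is the usual notation.

Let $p$ be the universal curve over this stack, with sections $s_1,\dots,s_n$. A character $\chi\in\Lambda^*(G):=\Hom(G,\Gm)=H^2(BG,\bbZ)$ defines a line bundle $\cL_\chi$ on the universal curve. We put
$$d(\chi):=\det Rp_*\cL_\chi,\qquad \lambda:=d(0),\qquad \psi_i:=s_i^*\omega_p .$$

\begin{theoremalpha}\label{MainA}(see \S\ref{s:Pic})
Let $G$ be a complex linear algebraic group, let $n\geq0$ and let $g\geq 4h(\pi_0(G))+8$. For every $\delta\in H_2(BG,\bbZ)$ the following hold.
\begin{enumerate}
\item The stack $\Bun^\delta_{G,g,n}$ is non-empty and connected, and $c_1$ identifies its Picard group with $H^2(\Bun^\delta_{G,g,n},\bbZ)$. In particular, for each $\tau\in H^4(BG,\bbZ)$ there is a unique line bundle $\langle\tau\rangle$ with first Chern class $p_*\tau$.
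\item Every line bundle on $\Bun^\delta_{G,g,n}$ can be written in exactly one way as
$$\lambda^{a}\otimes d(\chi)\otimes\langle\tau\rangle\otimes\bigotimes_{i=1}^n\big(\psi_i^{a_i}\otimes s_i^*\cL_{\chi_i}\big),$$
with $a,a_i\in\bbZ$, $\chi,\chi_i\in\Lambda^*(G)$ and $\tau\in H^4(BG,\bbZ)$.
\item For $n=0$ there is an exact sequence
$$0\to \bbZ\lambda\oplus H^4(BG,\bbZ)\to\Pic\Bun^\delta_{G,g,0}\to\Lambda^*(G)\to0,$$
and the extension is determined by $d(\chi+\chi')\otimes\lambda\cong d(\chi)\otimes d(\chi')\otimes\langle\chi\cup\chi'\rangle$.
\end{enumerate}
\end{theoremalpha}

The following cases of Theorem \ref{MainA} were known:
\begin{itemize}
\item $G$ trivial, by Harer and Arbarello--Cornalba \cite{AC};
\item $G$ connected, by Fringuelli--Viviani \cite{FV1}, with a topological treatment of $G=\Gm$ by Ebert--Randal-Williams \cite{ERW};
\item for $G$ finite, the description of the connected components in large genus, by Dunfield--Thurston \cite{DT};
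\item for $G=\bbZ/2\bbZ$, the torsion subgroup, by Sato \cite{Sato}.
\end{itemize}

\vspace{0.1cm}

Theorem \ref{MainA} comes from the case $d=2$ of a statement in all degrees $d$. Let $X$ be a connected CW complex and let $\Sigma_g$ be a closed oriented surface of genus $g$. We denote by $\cS_{g,n}(X)$ the homotopy quotient of the space of $\pi_1$-surjective maps $\Sigma_g\to X$ by the group of orientation-preserving diffeomorphisms fixing $n$ points. Let $E_X:=\MT\wedge X_+$, where $\MT$ is the Madsen--Tillmann spectrum. Let $\Omega^\infty_gE_X$ be the union of the components of $\Omega^\infty E_X$ of Euler characteristic $2-2g$. The Pontryagin--Thom construction and the restriction to the marked points give a map
$$\alpha:\cS_{g,n}(X)\longrightarrow\Omega^\infty_gE_X\times(\BSO\times X)^n .$$

\begin{theoremalpha}\label{MainB}(see Theorem \ref{T:stab} and \S\ref{s:MW})
Assume that $\pi_1(X)$ is finitely generated and that $h:=h(\pi_1(X))$ is finite. This holds, for example, if $\pi_1(X)$ is virtually polycyclic. Then $\alpha$ induces an isomorphism on $H_d(-,\bbZ)$ for $g\geq(h+2)(d+2)$.
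\end{theoremalpha}

The proof rests on a stability theorem for surfaces with boundary, for which the finiteness of $h$ is necessary as well as sufficient (see Remark \ref{R:sharp}). The closest earlier results are the following:
\begin{itemize}
\item for $X$ simply connected, Theorem \ref{MainB} is due to Cohen--Madsen \cite{CM1,CM2}, with the range improved in \cite{RW};
\item for $X=B\pi$, with $\pi$ finite or finitely generated abelian, Putman \cite{Put} proved homological stability for surfaces with boundary;
\item in the limit of infinite genus, statements of this type were proved by Galatius--Randal-Williams \cite{GRW17} for even-dimensional manifolds with general tangential structures. That work gives no range for surfaces.
\end{itemize}
We borrow two ideas. The induction in \S\ref{s:handles} follows the ``$k$-triviality'' argument of \cite{RW}, which is related to that of Ellenberg--Venkatesh--Westerland \cite{EVW}. The surgery on arcs in \S\ref{s:tubes} is the two-dimensional form of the way intersections are removed in \cite{GRW17}.

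Taking $X=BG$, we obtain the Mumford conjecture for every linear group.

\begin{coralpha}\label{MainC}(see \S\ref{s:coh})
Let $G$ be a complex linear algebraic group and let $g\geq (h(\pi_0(G))+2)(d+2)$.
\begin{enumerate}
\item In degrees at most $d$, the ring $H^*(\Bun^\delta_{G,g,0},\bbQ)$ is the polynomial ring on the classes $p_*(c_1(\omega_p)^j\cup c)$ of positive degree, where $j\geq0$ and $c$ runs through a homogeneous basis of $H^*(BG,\bbQ)$.
\item Let $G$ be finite. Let $\mathcal H$ be a connected component of the stack of connected $G$-Galois covers of $n$-pointed curves of genus $g$, with arbitrary ramification over the marked points and none elsewhere. Then $\mathcal H\to\cM_{g,n}$ induces an isomorphism on rational cohomology in degrees at most $d$.
\end{enumerate}
\end{coralpha}

In Section \ref{S:rig} we turn to the rigidification $\mathfrak{Bun}^\delta_{G,g,n}$ by the center $\mathscr Z(G)$. The center acts on each line bundle on $\Bun^\delta_{G,g,n}$ through a character, called its \emph{weight}. Let $\mu:\mathscr Z(G)\times G\to G$ be the multiplication.

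\begin{theoremalpha}\label{MainD}(see Section \ref{S:rig})
Under the assumptions of Theorem \ref{MainA}, the Picard group of $\mathfrak{Bun}^\delta_{G,g,n}$ is the kernel of $\wt:\Pic\Bun^\delta_{G,g,n}\to\Lambda^*(\mathscr Z(G))$. This homomorphism vanishes on $\lambda$ and on the $\psi_i$, and
$$\wt(d(\chi))=(\chi(\delta)+1-g)\,\chi_{|\mathscr Z(G)},\qquad \wt(s_i^*\cL_\chi)=\chi_{|\mathscr Z(G)},\qquad \wt(\langle\tau\rangle)=\mu^*\tau/\delta,$$
where the last expression is a slant product.
\end{theoremalpha}

For $G$ connected and reductive, the Picard group of the rigidification was computed in \cite{FV2}.

Our results have two limitations: we work only over $\bbC$, and we say nothing in small genus. The range is not optimal, and for connected $G$ it is weaker than those of \cite{FV1,RW}.

\subsection*{Notations}
Surfaces are compact, smooth and oriented. Homology is integral unless stated otherwise, and the homology of a map is the relative homology of its mapping cylinder. Homotopy quotients are written $\hq$. For a surface $W$, we denote by $\Diff_\partial(W)$ the group of orientation-preserving diffeomorphisms fixing the boundary pointwise, and we set $\Mod(W):=\pi_0\Diff_\partial(W)$.

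\section{Preliminaries}

Here we bound the invariant $h$ and recall the tools that we need on moduli spaces of surfaces.

\subsection{The invariant $h$}

Let $\rho$ be a homomorphism from the fundamental group of a connected surface to $\pi$. We call a closed curve, or a connected subsurface, \emph{null} if $\rho$ is trivial on it. Applying the definition of $h(\pi)$ repeatedly, we get:
\begin{equation}\label{E:many}
\text{a surface of genus $h(\pi)+k-1$ contains $k$ disjoint null one-holed tori.}
\end{equation}

\begin{lem}\label{L:h}
\noindent
\begin{enumerate}
\item If $\pi$ is cyclic, then $h(\pi)\leq2$.
\item If $\pi$ is finite, then $h(\pi)\leq2|\pi|$.
\item If $N$ is a normal subgroup of $\pi$, then $h(\pi)\leq h(N)+h(\pi/N)-1$.
\end{enumerate}
In particular, $h(\pi)$ is finite if $\pi$ is virtually polycyclic.
\end{lem}

\begin{proof}
(1) The homomorphism lifts to $\bbZ$. There it is a multiple of the intersection number with a non-separating simple closed curve. In genus two, the complement of such a curve contains a one-holed torus.

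(2) Put $r:=|\pi|$. On a surface of genus $r$, choose standard generators $a_i,b_i$ such that, for $0\le i<j\leq r$, the product $a_{i+1}\cdots a_j$ is represented by a simple closed curve meeting $b_j$ exactly once. Two of the $r+1$ elements $1,\rho(a_1),\dots,\rho(a_1\cdots a_r)$ coincide, so one of these curves is null.

By cutting repeatedly, we find in a surface of genus $2r$ a system of $r$ disjoint null curves with connected complement. Take them as the curves $b_i$ of a subsurface of genus $r$, and apply the previous paragraph once more. We obtain two null curves meeting exactly once. A neighborhood of their union is a null one-holed torus.

(3) By \eqref{E:many} there are $h(N)$ disjoint one-holed tori which are null for $\pi/N$. Joining them by bands, we get a subsurface of genus $h(N)$, with one boundary circle, whose fundamental group maps to $N$.
\end{proof}

\subsection{Moduli spaces of surfaces with a map}\label{s:moduli}

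Fix a connected CW complex $X$. A \emph{boundary condition} $P$ is a closed oriented $1$-manifold with a map to $X$. Given a connected surface $W$ of genus $g$ with boundary $P$, we let $\Map_\partial(W,X)$ be the space of maps extending the given one, and we set
$$\cN_g(P):=\Map_\partial(W,X)\hq\Diff_\partial(W).$$
We denote by $\cN^s_g(P)$ the union of the components consisting of $\pi_1$-surjective maps. Thus $\cN_g^s(\emptyset)=\cS_{g,0}(X)$.

An \emph{$X$-cobordism} $m$ from $P$ to $Q$ is a cobordism with a map to $X$ extending the boundary conditions. We always require every component of $m$ to meet $P$. Gluing $m$ defines maps $\cN_g(P)\to\cN_{g'}(Q)$ with $g'\geq g$. They preserve the spaces $\cN^s$, and we denote them again by $m$. Up to homotopy they depend only on the class of $m$ modulo diffeomorphisms and homotopies relative to the boundary. We write $\cong$ for this equivalence relation.

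A homotopy of boundary conditions is an invertible $X$-cobordism, so we may assume that $P\to X$ is constant on any given disjoint intervals. We say that $m$ is \emph{supported} on a union of intervals of $P$ if it is a trivial cylinder away from them. Two $X$-cobordisms with disjoint supports commute, so each induces a map on the homology of the other.

Let $b_0\neq b_1$ be points of $P$, and let $\gamma$ be a path in $X$ between their images. The \emph{tube} $t=t(b_0,b_1,\gamma)$ is the $X$-cobordism from $P$ to $P$ obtained from $P\times[0,1]$ by removing small discs around the points $(b_i,\frac12)$ and gluing in a cylinder, which is mapped to $X$ via $\gamma$. If $b_0$ and $b_1$ lie in a small interval and $\gamma$ is the image of the segment between them, we call the tube a \emph{trivial handle} and denote it by $\sigma$.

A foot of a tube can be slid along a path in an $X$-cobordism without changing the equivalence class, provided that $\gamma$ is concatenated with the image of that path. In particular, any two trivial handles on the same circle of $P$ are equivalent.

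\subsection{Resolutions}\label{s:res}

Let $W$ be a connected surface with boundary $P\neq\emptyset$. Suppose that $\Mod(W)$ acts on a set $A$, and that the stabilizer of each $a\in A$ is the mapping class group of a connected subsurface $W_a$. Let $N_a$ be the closure of $W\setminus W_a$.

The components of $\Diff_\partial(W)$ and of $\Diff_\partial(W_a)$ are contractible \cite{Gra}. Hence
\begin{equation}\label{E:orbits}
\big(A\times\Map_\partial(W,X)\big)\hq\Diff_\partial(W)\simeq\coprod_{a\in A/\Mod(W)}\Map_\partial(W,X)\hq\Diff_\partial(W_a).
\end{equation}
The term indexed by $a$ fibers, by restriction, over the space of maps $N_a\to X$ that extend the boundary condition on $N_a\cap P$. The fibers are the moduli spaces of $W_a$, for various boundary conditions $P'$. Each fiber maps to the moduli space of $W$ by gluing $N_a$.

A \emph{tethered chain} is a pair of simple closed curves meeting exactly once, joined by an arc to a fixed interval $I\subset P$.

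\begin{fact}[\cite{HV}; see also {\cite[\S5.6]{RWW}}]\label{F:HV}
Let $W$ have genus $g$. The isotopy classes of systems of disjoint tethered chains, ordered along $I$, form a semi-simplicial set $K_\bullet(W)$ which is $\frac{g-3}2$-connected. The group $\Mod(W)$ acts transitively on $K_p(W)$. The stabilizer of a $p$-simplex is the mapping class group of the complement of a regular neighborhood of $I$ and the tethered chains. This complement is connected of genus $g-p-1$.
\end{fact}

\section{Homological stability}

Throughout this section we assume that:
\begin{itemize}
\item[$\star$] $X$ is a connected CW complex, and $h:=h(\pi_1(X))$ is finite.
\end{itemize}
We treat first trivial handles, then tubes, and then arbitrary $X$-cobordisms.

\subsection{Trivial handles}\label{s:handles}

\begin{prop}\label{P:handle}
Let $P\neq\emptyset$. The $d$-th homology group $C_d(g,P)$ of the map $\sigma:\cN_g(P)\to\cN_{g+1}(P)$ vanishes for $g\geq(h+2)(d+1)$.

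In particular, for $g\geq(h+2)(d+2)$, the map $\sigma:\cN^s_g(P)\to\cN^s_{g+1}(P)$ is bijective on $H_d$ and surjective on $H_{d+1}$.
\end{prop}

\begin{proof}
The second assertion follows from the first, because $\sigma$ does not change the image of the fundamental group. We prove the first by induction on $d$, for all $P$ at once. Let $J$ be the support of $\sigma$, and choose an interval $I$ disjoint from $J$ on the same circle.

\underline{Step 1:} If $g\geq(h+2)d+2$, then $C_d(g,P)$ is generated by the images of the groups $C_d(g-1,P')$ under $X$-cobordisms of genus one supported on $I$.

Let $W$ have genus $g$, and let $W'$ be obtained from it by gluing $\sigma$. Consider the map of semi-simplicial spaces
\begin{equation}\label{E:resK}
\big(K_\bullet(W)\times\Map_\partial(W,X)\big)\hq\Diff_\partial(W)\to\big(K_\bullet(W')\times\Map_\partial(W',X)\big)\hq\Diff_\partial(W').
\end{equation}
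Since $g\geq2d+1$, both $K_\bullet(W)$ and $K_\bullet(W')$ are $(d-1)$-connected by Fact \ref{F:HV}. By the five lemma, the $d$-th homology of the realization of \eqref{E:resK} surjects onto $C_d(g,P)$.

This homology is computed by a spectral sequence whose term $E^1_{p,q}$ is the $q$-th homology of \eqref{E:resK} in simplicial degree $p$. By \S\ref{s:res}, for $p\leq d$ that map is a map of fibrations over one and the same base. On the fibers it is
$$\sigma:\cN_{g-p-1}(P')\to\cN_{g-p}(P').$$
For $1\leq p\leq d$ we have $g-p-1\geq(h+2)(d-p+1)$. By induction, $C_q(g-p-1,P')=0$ for $q\leq d-p$, so the Serre spectral sequence gives $E^1_{p,d-p}=0$. In the same way $C_q(g-1,P')=0$ for $q<d$, so $E^1_{0,d}$ is generated by the groups $C_d(g-1,P')$ of the fibers. This proves Step 1.

\underline{Step 2:} An $X$-cobordism of genus $h+1$ supported on $I$ induces the zero map on $C_d$.

By \eqref{E:many}, the part of the cobordism over $I$ contains two disjoint null one-holed tori. They have the homotopy type of graphs, so after a homotopy the map to $X$ is constant on each of them. Join them to the incoming boundary by disjoint arcs. This shows that the cobordism is equivalent, through cobordisms supported on $I$, to $\sigma_I\circ\sigma_I$ followed by a further cobordism. Here $\sigma_I$ is a trivial handle on $I$.

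Now $\sigma_I$ induces maps between the exact sequences
$$0\to\coker H_d(\sigma)\to C_d\to\ker H_{d-1}(\sigma)\to0$$
for consecutive genera. Since $\sigma_I\cong\sigma$, these maps vanish on the two outer terms. Hence $\sigma_I\circ\sigma_I$ vanishes on $C_d$.

\vspace{0.1cm}

If $g\geq(h+2)(d+1)$, then Step 1 applies in each of the genera $g,g-1,\dots,g-h$. So $C_d(g,P)$ is generated by the images of maps which are zero by Step 2.
\end{proof}

\subsection{Tubes}\label{s:tubes}

Fix a tube $t=t(b_0,b_1,\gamma)$ on $P$. We may assume that $b_0$ and $b_1$ lie in disjoint intervals $B_0$ and $B_1$ on which the boundary condition is constant. Choose a point $x_1\neq b_1$ in $B_1$. Choose points $b,x_0\in B_0$ such that $b,b_0,x_0$ occur in this order. In this subsection, $\sigma$ is the trivial handle at $b$.

Let $W$ be connected with boundary $P$, and let $f\in\Map_\partial(W,X)$ be $\pi_1$-surjective. We define a simplicial complex $Y(W,f)$. A $p$-simplex is an isotopy class of systems of $p+1$ embedded arcs from $x_0$ to $x_1$, disjoint except at their ends, such that:
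\begin{itemize}
\item[(a)] $f$ sends each arc to a path homotopic to $\gamma$;
\item[(b)] the complement of the arcs is connected, and $f$ is $\pi_1$-surjective on it.
\end{itemize}
We order the vertices of a simplex according to how they leave $x_0$. The complex depends only on the homotopy class of $f$.

\begin{lem}\label{L:null}
Every finite subcomplex of $Y(W,f)$ becomes null-homotopic after sufficiently many trivial handles are glued to $W$. Moreover, the complex itself eventually becomes non-empty.
\end{lem}

\begin{proof}
We will use the following observation. Suppose that a system of arcs satisfies (b). Let $\beta$ be a further arc, disjoint from the system, and suppose that some null closed curve crosses $\beta$ exactly once and misses the system. Then the enlarged system satisfies (b). Indeed, any path crossing $\beta$ can be rerouted along that curve without changing its homotopy class in $X$.

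Represent the vertices of the finite subcomplex by arcs, in such a way that those spanning a simplex are disjoint. Since $f$ is $\pi_1$-surjective, there is an immersed arc $\beta$ from $x_0$ to $x_1$ satisfying (a). We take it in general position, and we let it leave $x_0$ closer than all the other arcs to the side of $b$. By a \emph{crossing} we mean a double point of $\beta$, or an interior intersection of $\beta$ with another arc. Let $k$ be the number of crossings.

Glue $k+1$ trivial handles $T_0,\dots,T_k$. Reroute the beginning of $\beta$ so that it runs once through each of them, in this order. This creates no crossings and preserves (a). In $T_j$ choose simple closed curves $a_j$ and $c_j$ meeting exactly once, such that $c_j$ crosses $\beta$ exactly once and $a_j$ misses $\beta$. These curves are null, and they miss the other arcs.

We now remove the crossings one at a time, using $T_k,T_{k-1},\dots,T_1$ in turn. Let $T_j$ be the next unused handle and let $q$ be the first crossing along $\beta$. Let $\eta$ be the other strand through $q$. It is either one of the other arcs or a later part of $\beta$. Replace $\eta$ by its band sum $\eta'$ with $c_j$, taken along the segment of $\beta$ between $c_j$ and $q$.

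The interior of this segment contains no crossing. So the operation removes $q$ and creates no new intersections. It preserves (a), because $c_j$ is null, and it does not touch $T_0,\dots,T_{j-1}$.

Suppose that $\eta$ represents a vertex. The band is attached to one side of $\eta$, so $\eta'$ can be pushed off $\eta$. Moreover, $\eta'$ is disjoint from every arc that is disjoint from $\eta$. The null curve $a_j$ crosses $\eta'$ exactly once and misses the other arcs. By the observation, $\eta'$ spans a simplex with every simplex of the subcomplex containing $\eta$. Hence replacing $\eta$ by $\eta'$ changes the inclusion of the subcomplex by a homotopy.

At the end, $\beta$ is embedded and disjoint from all the other arcs. The null curve $c_0$ crosses $\beta$ exactly once and misses the others. By the observation, $\beta$ is a vertex, and the homotoped subcomplex lies in its star.
\end{proof}

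\begin{prop}\label{P:tube}
Every tube $t:\cN^s_g(P)\to\cN^s_{g+1}(P)$ is bijective on $H_d$ for $g\geq(h+2)(d+2)$.
\end{prop}

\begin{proof}
Let $\mathbf H_d(P)$ be the colimit, along $\sigma$, of the groups $H_d(\cN^s_g(P))$. The tube induces an endomorphism $e=\sigma^{-1}t$ of $\mathbf H_d(P)$. By Proposition \ref{P:handle}, it suffices to show that $e$ is the identity.

In $t\circ t$, slide one foot of the second tube through the first tube. This gives $t\circ t\cong\sigma\circ t$, so that
\begin{equation}\label{E:idem}
e^2=e .
\end{equation}
Let $\mathbf D_d(P)$ be the colimit, along $\sigma$, of the $d$-th homology groups of the maps $t$. We argue by induction on $d$, for all $P$ and $t$ at once. So we may assume that $e$ is the identity in degrees less than $d$. Then $\mathbf D_q(P)=0$ for $q<d$, and $\mathbf D_d(P)$ is the cokernel of $e$ on $\mathbf H_d(P)$. By \eqref{E:idem}, it is enough to prove that $\mathbf D_d(P)=0$.

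For $W$ of genus $g$, consider the semi-simplicial space
$$Z_p(W):=\{(a,f): f \text{ is $\pi_1$-surjective},\ a\in Y_p(W,f)\}\hq\Diff_\partial(W).$$
Its realization fibers over $\cN_g^s(P)$ with fibers $|Y(W,f)|$. By Lemma \ref{L:null} and the Serre spectral sequence, this projection is a homology isomorphism in the colimit along $\sigma$. The tube $t$ induces maps of these resolutions, commuting with $\sigma$.

The orbits of $\Mod(W)$ on systems of $p+1$ arcs with connected complement are classified by the order in which the arcs arrive at $x_1$. For $g$ large compared with $p$, all orders occur. By \S\ref{s:res}, on each orbit $t$ induces a map of fibrations over one and the same base. The fibers are the moduli spaces $\cN^s$ of the cut surface. Its boundary $P'$ still contains $b$, $b_0$ and $b_1$, and the map on the fibers is the tube $t$ on $P'$.

Pass to the colimit along $\sigma$. Since $\mathbf D_q(P')=0$ for $q<d$, the two spectral sequences used in Step 1 of Proposition \ref{P:handle} show that $\mathbf D_d(P)$ is generated by the images of the maps
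$$m:\mathbf D_d(P')\to\mathbf D_d(P).$$
Here $m$ runs through the $X$-cobordisms that glue back a neighborhood of a single arc satisfying (a).

In $t\circ m$, slide the foot of the tube at $b_1$ along $B_1$, then along this arc, and then along $B_0$ until it is next to $b_0$. By (a), the tube becomes a trivial handle. So $t\circ m\cong\sigma\circ m$, that is, $e\circ m=m$. Therefore $m$ induces the zero map on the cokernels of $e$, and $\mathbf D_d(P)=0$.
\end{proof}

\subsection{Arbitrary cobordisms}

We can now prove the analogue of Harer's theorem \cite{Har}.

\begin{teo}\label{T:stab}
Let $m$ be an $X$-cobordism from $P\neq\emptyset$ to $Q$, where $Q$ may be empty. Then $m:\cN^s_g(P)\to\cN^s_{g'}(Q)$ is bijective on $H_d$ for $g\geq(h+2)(d+2)$.
\end{teo}

\begin{proof}
Every component of $m$ meets $P$, so $m$ is obtained by attaching $1$-handles and then $2$-handles. We distinguish three cases.

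\underline{Case I:} $m$ attaches a $1$-handle.

The reflected cobordism $\overline m$ from $Q$ to $P$ also attaches a $1$-handle. The composite $\overline m\circ m$ is the tube along the core of the handle, and $m\circ\overline m$ is the tube along its cocore. By Proposition \ref{P:tube}, both are bijective on $H_d$. So $\overline m$ is bijective on $H_d(\cN^s_{g'}(Q))$, and then $m$ is bijective as well.

\underline{Case II:} $m$ attaches a disc, and $Q\neq\emptyset$.

Homotope the map on the trivial cobordism $Q\times[0,1]$, relative to the boundary, so that on an interior disc it agrees with the map on the attached disc. Removing that disc gives a $1$-handle attachment $m'$ from $Q$ to $P$, and $m\circ m'$ is trivial. By Case I, $m$ is bijective on $H_d$. Note also that $m$ is surjective on homology in every degree.

\underline{Case III:} $m$ attaches a disc, and $Q=\emptyset$.

We argue as in \cite{RW}. We may assume that the map on the disc is constant. Let $V$ be either $\Sigma_g$ or $\Sigma_g$ with the disc removed. Let $F_p(V)$ be the space of ordered configurations of $p+1$ interior points of $V$. Then $F_\bullet(V)$ is a topological flag complex in which any finite set of vertices has a common neighbor. Its realization is therefore weakly contractible \cite[Thm.~6.2]{GRW14}.

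Hence the moduli space $\cN^s$ of $V$ is the realization of the semi-simplicial space formed by the moduli spaces of $V$ with $p+1$ marked points. The $p$-th of these fibers over $(\BSO\times X)^{p+1}$. The fiber is the moduli space $\cN^s$ of $V$ with $p+1$ further discs removed, with constant boundary conditions.

On the fibers, $m$ induces a map as in Case II, whose homology vanishes in degrees at most $d+1$. By the Serre spectral sequence and the spectral sequence of a semi-simplicial space, the homology of $m$ vanishes in the same degrees.
\end{proof}

\begin{rmk}\label{R:sharp}
The finiteness of $h$ cannot be dropped. Suppose that $\sigma:\cN_g(P)\to\cN_{g+1}(P)$ is surjective on $H_0$ for every boundary condition $P$ on a circle. Then $h(\pi_1(X))\leq g+1$, by definition. So the vanishing in Proposition \ref{P:handle} holds for large $g$, uniformly in $P$, if and only if $h$ is finite.

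Theorem \ref{MainB} also fails for general $X$. If $X$ is a closed surface of genus two, the maps $\Sigma_g\to X$ have bounded degree, so $\alpha$ is never surjective on $H_0$.
\end{rmk}

\subsection{The stable homology}\label{s:MW}

Let $\cC$ be the topological category whose objects are the boundary conditions. Its morphisms are the cobordisms with a map to $X$ in which every component meets the \emph{outgoing} boundary.

\begin{fact}[{\cite[\S\S5--7]{GMTW}}]\label{F:GMTW}
\noindent
\begin{enumerate}
\item The Pontryagin--Thom construction gives a weak equivalence $\Omega B\cC\simeq\Omega^\infty E_X$.
\item Let $u$ be an endomorphism of an object $S$, and let $F(P)$ be the mapping telescope of $\cC(P,S)$ under composition with $u$. Suppose that every morphism $P'\to P$ induces a homology isomorphism $F(P)\to F(P')$. Then the natural map from $F(P)$ to the space of paths from $P$ to $S$ in $B\cC$ is a homology isomorphism.
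\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{MainB}]
Let $S$ be a circle with a constant map. Since $\pi_1(X)$ is finitely generated, there is a connected endomorphism $u$ of $S$, of genus $r>0$, whose map to $X$ is $\pi_1$-surjective.

The morphisms from $P$ to $S$ are connected surfaces, and they become $\pi_1$-surjective after composition with $u$. Hence
$$H_*(F(P))=\bigoplus_{k\in\bbZ}\ \varinjlim_j H_*\big(\cN^s_{k+jr}(-P\sqcup S)\big).$$
By Theorem \ref{T:stab}, the hypothesis of Fact \ref{F:GMTW}(2) is satisfied.

Take $P=\emptyset$, and close off $S$ with a disc. Up to a translation, Fact \ref{F:GMTW} identifies the summand indexed by $k=g$ with $H_*(\Omega^\infty_gE_X)$. Assume now that $g\geq(h+2)(d+2)$. By Theorem \ref{T:stab}, the Pontryagin--Thom map
\begin{equation}\label{E:PT}
\cN^s_g(S)\to\Omega^\infty_gE_X
\end{equation}
is bijective on $H_q$ for $q\leq d$. It is also surjective on $H_{d+1}$. Indeed, this is so in large genus, $\sigma$ is surjective on $H_{d+1}$ by Proposition \ref{P:handle}, and $\sigma$ corresponds to a translation of $\Omega^\infty E_X$.

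For $n=0$ we conclude by Case III of Theorem \ref{T:stab}.

For $n\geq1$, the map $\alpha$ is a map of fibrations over $(\BSO\times X)^n$. On the fibers, it closes off $n-1$ of the $n$ boundary circles and then applies \eqref{E:PT}. By the above and by Case II of Theorem \ref{T:stab}, the homology of this composite vanishes in degrees at most $d+1$. So does the homology of $\alpha$.
\end{proof}

\section{The Picard group of $\Bun^\delta_{G,g,n}$}

In this section $G$ is a complex linear algebraic group and $g\geq2$. The space $BG$ is the classifying space of a maximal compact subgroup of $G$. Its homology groups are therefore finitely generated, and they are finite in odd degrees.

\subsection{The cohomology of the stack}\label{s:coh}

\begin{fact}\label{F:top}
\noindent
\begin{enumerate}
\item The union of the stacks $\Bun^\delta_{G,g,n}$ has the homotopy type of $\cS_{g,n}(BG)$, compatibly with the universal curve and the universal bundle.
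\item The groups $\pi_i\MT$ vanish for $i<-2$. For $i=-2,-1,0,1,2$ they are $\bbZ,0,\bbZ,0,\bbZ$. The group $\pi_0$ is generated by the $2$-sphere, and $H^2(\Omega_0^\infty\MT,\bbZ)$ is freely generated by $c_1(\lambda)$.
\end{enumerate}
\end{fact}

\begin{proof}
Part (1) is the description of Atiyah--Bott \cite{AB}; see \cite{ERW} for its version over $\cM_g$. It holds because the complex structures on a surface, and the holomorphic structures on a smooth $G$-bundle over a curve, form contractible spaces. For part (2), see \cite{MT,MW,AC}.
\end{proof}

By the Atiyah--Hirzebruch spectral sequence, $\pi_0E_X=\bbZ\oplus H_2(X)$. The two factors record the Euler characteristic and the image of the fundamental class. Theorem \ref{MainB} therefore shows that, for $g\geq(h(\pi_0(G))+2)(d+2)$ and for every $\delta$, the map $\alpha$ followed by a translation induces an isomorphism
\begin{equation}\label{E:hom}
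H_d(\Bun^\delta_{G,g,n})\xrightarrow{\cong}H_d\big(\Omega^\infty_0E_{BG}\times(\BSO\times BG)^n\big).
\end{equation}
Here and below, $\Omega_0^\infty$ denotes the component of the base point.

\begin{proof}[Proof of Corollary \ref{MainC}]
The ring $H^*(\Omega^\infty_0E,\bbQ)$ is the free graded-commutative algebra on $H^{>0}(E,\bbQ)$. So part (1) follows from \eqref{E:hom} and the Thom isomorphism. This also proves part (2) for $n=0$.

Let $n\geq1$, and let $W$ be a surface of genus $g$ with $n$ boundary circles. The group $\Mod(W)$ is a central extension of $\Gamma:=\pi_1(\cM_{g,n})$ by $\bbZ^n$. Write the permutation representation of $\Gamma$ on the fiber of $\mathcal H$ as $\bbQ\oplus U$. We must show that $H_q(\Gamma,U)=0$ for $q\leq d$.

A cover in $\mathcal H$ defines a map $W\to BG$, and hence a component of some $\cN^s_g(P)$. This component is the classifying space of a subgroup $\Gamma'\subseteq\Mod(W)$ of finite index which fixes the cover. Close off $W$ by gluing its mirror image, and apply Theorems \ref{T:stab} and \ref{MainB} to $BG$ and to a point. Since $BG$ is rationally acyclic, we find that $\Gamma'$ and $\Mod(W)$ have the same rational homology in degrees at most $d$.

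As $\bbQ\oplus U$ is a direct summand of $\bbQ[\Mod(W)/\Gamma']$, it follows that $H_q(\Mod(W),U)=0$ for $q\leq d$. In the Hochschild--Serre spectral sequence of the central extension, the first non-zero group $H_q(\Gamma,U)$ survives. So this group has $q>d$.
\end{proof}

\subsection{The second cohomology group of the infinite loop space}

Let $X$ be a connected CW complex. By the Thom isomorphism, a class $\tau\in H^4(X,\bbZ)$ defines a class $[\tau]\in H^2(\Omega^\infty E_X,\bbZ)$, which pulls back to $p_*\tau$.

A class $\chi\in H^2(X,\bbZ)$ is a line bundle on $X$. By the Thom isomorphism in $K$-theory, it defines an infinite loop map $\Omega^\infty E_X\to\bbZ\times B\mathrm U$. Let $[d(\chi)]$ be its first Chern class, and put $[\lambda]:=[d(0)]$. By the index theorem for families, $[d(\chi)]$ pulls back to $c_1(d(\chi))$.

All these classes are primitive. So they are compatible with the translations between the components of $\Omega^\infty E_X$.

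\begin{prop}\label{P:H2}
If $H_1(X)$ and $H_3(X)$ are finite, then the map
$$\bbZ\times H^2(X,\bbZ)\times H^4(X,\bbZ)\to H^2(\Omega_0^\infty E_X,\bbZ),\qquad(a,\chi,\tau)\mapsto a[\lambda]+[d(\chi)]+[\tau]$$
is a bijection.
\end{prop}

\begin{proof}
Let $I_\bbZ$ be the Anderson dual of the sphere spectrum. For every spectrum $E$ there is a natural exact sequence
\begin{equation}\label{E:And}
0\to\Ext(\pi_1E,\bbZ)\to[E,\Sigma^2I_\bbZ]\to\Hom(\pi_2E,\bbZ)\to0 .
\end{equation}
In particular $\Omega_0^\infty\Sigma^2I_\bbZ=K(\bbZ,2)$. This gives a natural map $[E,\Sigma^2I_\bbZ]\to H^2(\Omega_0^\infty E,\bbZ)$.

\underline{Step 1:} This map is bijective if $\pi_1E$ is finite.

The spectral sequence of the universal cover gives an exact sequence
$$0\to H^2(B\pi_1E,\bbZ)\to H^2(\Omega_0^\infty E,\bbZ)\to\Hom(\pi_2E,\bbZ).$$
The sequence \eqref{E:And} maps to it. The map is the identity on the right, and on the left it is the isomorphism $\Ext(\pi_1E,\bbZ)\cong H^2(B\pi_1E,\bbZ)$. The claim follows.

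\vspace{0.1cm}

By Fact \ref{F:top}(2) and the Atiyah--Hirzebruch spectral sequence, $\pi_1E_X$ is built from subquotients of $H_1(X)$ and $H_3(X)$, so it is finite. By Step 1, the group to be computed is $D^0(X):=[E_X,\Sigma^2I_\bbZ]$. Here $D$ is a generalized cohomology theory, and $D^0(X)=\bbZ[\lambda]\oplus\widetilde D^0(X)$.

By \eqref{E:And}, in non-negative degrees the homotopy groups of $D$ are $\bbZ$ in degrees $0,2,4$ and zero otherwise. Since $H^1(X,\bbZ)=0$, the Atiyah--Hirzebruch spectral sequence gives a natural exact sequence
\begin{equation}\label{E:AH}
0\to H^4(X,\bbZ)\xrightarrow{i}\widetilde D^0(X)\xrightarrow{j}H^2(X,\bbZ).
\end{equation}

\underline{Step 2:} We have $[\tau]=\pm i(\tau)$.

By naturality, it suffices to treat the fundamental class of $X=K(\bbZ,4)$. There $i$ is an isomorphism of infinite cyclic groups. By the Hurewicz theorem, $[\tau]$ takes the value $\pm1$ on a generator of $\pi_2(\MT\wedge X)=H_4(X)$. So $[\tau]$ is a generator.

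\underline{Step 3:} We have $j([d(\chi)]-[\lambda])=\pm\chi$.

By naturality applied to $K(\bbZ,2)$, the left hand side equals $N\chi$ for a universal integer $N$. We compute $N$ on $X=S^2$, where $j$ identifies $\widetilde D^0(S^2)$ with $\Hom(\pi_0\MT,\bbZ)$. The generator of $\pi_0\MT$ corresponds to the trivial family of rational curves over $\mathbb P^1$, with the line bundle pulled back from $\mathcal O(1)$ on the base. For this family $d(\chi)$ has degree one and $\lambda$ is trivial. So $N=\pm1$.

\vspace{0.1cm}

Steps 2 and 3, together with \eqref{E:AH}, prove the Proposition.
\end{proof}

\subsection{Algebraic line bundles}\label{s:Pic}

\begin{lem}\label{L:c1}
Let $\cX$ be a connected component of $\Bun_{G,g,n}$, and consider the homomorphism $c_1:\Pic\cX\to H^2(\cX,\bbZ)$.
\begin{enumerate}
\item If a non-zero multiple of a class $c$ lies in the image of $c_1$, then so does $c$.
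\item If $H^1(\cX,\bbQ)=0$, then $c_1$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
By the Kummer sequence and the comparison between \'etale and singular cohomology, $\Pic\cX/N$ injects into $H^2(\cX,\bbZ/N\bbZ)$ for every $N\geq1$.

(1) If $Nc=c_1(L)$, it follows that $L=M^N$ for some line bundle $M$. The class $c-c_1(M)$ is killed by $N$, so it is the Bockstein of a $\mu_N$-torsor. It is then the first Chern class of the line bundle associated with that torsor.

(2) The kernel of $c_1$ lies in $N\Pic\cX$ for every $N$. So it suffices to show that $\Pic\cX$ is finitely generated.

Let $\mathcal U\subseteq\cX$ be the open substack where the induced bundle under the reductive quotient of $G$ has semistable adjoint bundle. It is smooth and of finite type. It is also a quotient stack, as one sees by choosing a faithful representation of $G$. A Harder--Narasimhan stratum with nilradical $\mathfrak n$ has codimension $\deg\mathfrak n+(g-1)\operatorname{rk}\mathfrak n\geq2$. Hence $\cX$ and $\mathcal U$ have the same Picard group and the same $H^1$.

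By the usual approximation of quotient stacks, these two groups also agree with those of a smooth connected algebraic space $V$ of finite type. Let $\overline V$ be a smooth projective variety birational to $V$. The regular $1$-forms on $\overline V$ are regular on $V$, and they inject into $H^1(V,\bbC)=0$. So $\Pic\overline V$ is finitely generated, and hence so is $\Pic V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainA}]
Put $\cX:=\Bun^\delta_{G,g,n}$. By the assumption on $g$, the isomorphism \eqref{E:hom} holds for $d\leq2$. So $\cX$ is non-empty and connected, $H^1(\cX,\bbQ)=0$, and the K\"unneth formula gives
$$H^2(\cX,\bbZ)=H^2(\Omega_0^\infty E_{BG},\bbZ)\oplus\bigoplus_{i=1}^n\big(\bbZ\, c_1(\psi_i)\oplus\Lambda^*(G)\big).$$
By Proposition \ref{P:H2}, every class can be written in exactly one way as
$$a\,c_1(\lambda)+c_1(d(\chi))+p_*\tau+\sum_{i=1}^n\big(a_ic_1(\psi_i)+c_1(s_i^*\cL_{\chi_i})\big).$$
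By Lemma \ref{L:c1}(2), $c_1$ is injective. For parts (1) and (2), it remains to show that each class $p_*\tau$ is algebraic.

The space $H^4(BG,\bbQ)$ is spanned by the classes $\mathrm{ch}_2(V)$ of the representations $V$ of $G$. By Grothendieck--Riemann--Roch, $2p_*\mathrm{ch}_2(V)$ is the rational first Chern class of
$$\det Rp_*(V\oplus V^\vee)\otimes\lambda^{-2\dim V}.$$
Since $H^2(\cX,\bbZ)$ is finitely generated, a non-zero multiple of $p_*\tau$ is algebraic. By Lemma \ref{L:c1}(1), so is $p_*\tau$.

Finally, $d(\chi+\chi')\otimes d(\chi)^{-1}\otimes d(\chi')^{-1}\otimes\lambda$ is the Deligne pairing of $\cL_\chi$ and $\cL_{\chi'}$. Its first Chern class is $p_*(\chi\cup\chi')$. Together with part (2), this proves part (3).
\end{proof}

\begin{rmk}
Since $c_1$ is surjective, the Kummer sequence identifies the torsion subgroup of $H^2_{\text{\'et}}(\cX,\Gm)$ with that of $H^3(\cX,\bbZ)$. So, in the range of Theorem \ref{MainA}, the cohomological Brauer group of $\cX$ is dual to the torsion subgroup of the right hand side of \eqref{E:hom} for $d=2$.
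\end{rmk}

\begin{ese}\label{Ex:groups}
Let $n=0$ and $g\geq16$.
\begin{enumerate}
\item For $G=\bbZ/r\bbZ$, let $\chi$ generate $\Lambda^*(G)$. The torsion of the Picard group is generated by $x=d(\chi)\otimes\lambda^{-1}$ and $y=\langle\chi^2\rangle$, with the relations $ry=0$ and $rx+\binom r2y=0$. Hence the Picard group is $\bbZ\oplus(\bbZ/r\bbZ)^2$ for $r$ odd, and $\bbZ\oplus\bbZ/2r\bbZ\oplus\bbZ/\frac r2\bbZ$ for $r$ even.
\item For $G=\mathrm O_r$ with $r\geq3$, we have $H^4(BG,\bbZ)=\bbZ\oplus(\bbZ/2\bbZ)^2$. The square of the class of the determinant character is non-zero. Hence the Picard group is $\bbZ^2\oplus\bbZ/4\bbZ\oplus\bbZ/2\bbZ$.
\end{enumerate}
\end{ese}

\section{The rigidification of $\Bun^\delta_{G,g,n}$ by the center}\label{S:rig}

The center $\mathscr Z(G)$ acts functorially on every $G$-bundle. The resulting rigidification
$$\Bun^\delta_{G,g,n}\to\mathfrak{Bun}^\delta_{G,g,n}$$
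is a gerbe banded by $\mathscr Z(G)$.

\begin{proof}[Proof of Theorem \ref{MainD}]
Pull-back along a gerbe identifies the line bundles on the base with the line bundles on which the band acts trivially. This proves the first assertion.

To compute the weights, fix a pointed curve $C$ and a bundle $E$ on it of type $\delta$. They define a morphism $B\mathscr Z(G)\to\Bun^\delta_{G,g,n}$. The weight of a line bundle is the first Chern class of its pull-back, which lies in $H^2(B\mathscr Z(G),\bbZ)=\Lambda^*(\mathscr Z(G))$.

The line bundles $\lambda$ and $\psi_i$ come from $\cM_{g,n}$, so they have weight zero. The center acts on $\cL_\chi$ through $\chi$, and the restriction of $\cL_\chi$ to $C$ has Euler characteristic $\chi(\delta)+1-g$. This gives the first two formulas.

The pull-back of the universal bundle to $B\mathscr Z(G)\times C$ is classified by the composite
$$B\mathscr Z(G)\times C\xrightarrow{\mathrm{id}\times E}B\mathscr Z(G)\times BG\xrightarrow{B\mu}BG.$$
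Integrating the pull-back of $\tau$ along $C$ gives $\mu^*\tau/\delta$, which is the third formula.
\end{proof}

\begin{ese}
Let $G=\bbZ/2\bbZ$, $n=0$ and $g\geq16$. The rigidification is the finite \'etale cover of $\cM_g$ parametrizing the points of order two of the Jacobian. By Example \ref{Ex:groups} and Theorem \ref{MainD}, its Picard group is $\bbZ\oplus\bbZ/4\bbZ$ for $g$ odd and $\bbZ\oplus\bbZ/2\bbZ$ for $g$ even. The torsion subgroups agree with the abelianizations computed by Sato \cite{Sato}.
\end{ese}

\end{document}
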